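\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\mn{\medskip\noindent}
\def\ep{\epsilon}
\def\CC{\mathcal{C}}
\def\cS{\mathcal{S}}
\def\ZZ{\mathbb{Z}}

\begin{document}

\title{The Two Critical Values of the Contact Process\\ on Galton-Watson Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a recursive bound for the contact process on finite trees that has the right
exponential order on stars. With it we determine the critical values $\lambda_1$ and
$\lambda_2$ for global and local survival on a Galton-Watson tree, up to constant factors,
for all offspring distributions with mean bounded away from 1. We also show that
$\lambda_2=\max\{\lambda_1,\lambda_*\}$, where $\lambda_*$ is the point at which a moment
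of the occupation time of the root diverges. It follows that the intermediate phase can be
missing: there are Galton-Watson trees, even with bounded degrees and no leaves, that have
$0<\lambda_1=\lambda_2$. This happens whenever a subexponential distribution with finite
mean is cut off far enough out, and in that case we find the exact asymptotics of the
common value. For geometric($p$) offspring and small $p$ the phase is present, with
$\lambda_1\sim p$ and $\lambda_2$ of order $\sqrt p$. Finally, we prove a conjecture of
Huang and Durrett about random graphs with stretched exponential degrees.
\end{abstract}

\section{Introduction}

The contact process, which goes back to Harris \cite{Har}, describes an infection on a
graph. Each infected vertex recovers at rate 1 and infects each neighbor at rate $\lambda$.
On a tree with root $o$, let $\xi_t$ be the infected set at time $t$ when $\xi_0=\{o\}$.
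There are two ways for the infection to survive, and hence two critical values:
\begin{align*}
\lambda_1&=\inf\{\lambda: P(\xi_t\ne\emptyset\hbox{ for all }t)>0\},\\
\lambda_2&=\inf\{\lambda: P(o\in\xi_t\hbox{ for arbitrarily large }t)>0\}.
\end{align*}
Pemantle \cite{Pem}, Liggett \cite{Lig} and Stacey \cite{Sta} proved that
$\lambda_1<\lambda_2$ on regular trees of degree at least 3, and Huang \cite{Hua} extended
this to periodic trees. Fernley \cite{Fer} has recently identified the limit of
$\sqrt d\,\lambda_2$ on the $d$-regular tree. In the other direction, Pemantle and Stacey
\cite{PS} constructed trees of bounded degree and uniformly exponential growth with
$\lambda_1=\lambda_2$. Our subject is the size of the two critical values on Galton-Watson
trees, and whether they differ.

\subsection{Results for stars and finite trees}

For small $\lambda$, a star with $k$ leaves holds the infection for a time of about
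$\exp(\lambda^2k)$. See \cite{Pem,CD,HD,HDp} for a sequence of improving estimates and
\cite{Jo} for exact asymptotics at fixed $\lambda$. To prove extinction one needs an upper
bound that still applies when the leaves are replaced by arbitrary trees. Bhamidi, Nam,
Nguyen and Sly \cite{BNNS} showed that a certain mean excursion time satisfies
$S_v\le\prod_w(1+\lambda S_w)$, where the product is over the children of $v$. On a star
this gives $\exp(\lambda k)$, because it waits for every leaf to recover.

We will wait only for those infections that are going to come back. Write $w\prec v$ if
$w$ is a child of $v$. On a finite rooted tree define, starting with $B_v=1$ at the leaves,
\beq\label{rec}
B_v=\prod_{w\prec v}Q_w^2\cdot\Big(1+\sum_{w\prec v}\frac{\lambda^2B_w}{Q_w^2}\Big),
\qquad
Q_v=\min\Big\{1+\lambda\sqrt{B_v},\ \frac1{(1-\lambda^2B_v)^+}\Big\}.
\eeq
Lemma \ref{tree} bounds the expected infection time of every vertex in terms of these
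numbers. At the root the bound is $\sqrt{B_o}$. Using the second term in the minimum when
$\lambda^2B_v\le1/4$ and the first otherwise, we see that
\beq\label{simple}
Q_v^2\le1+5\lambda^2B_v,\qquad
B_v\le\prod_{w\prec v}(Q_w^2+\lambda^2B_w)\le\prod_{w\prec v}(1+6\lambda^2B_w).
\eeq
Thus each child now costs $\lambda^2$ instead of $\lambda$.

\subsection{Galton-Watson trees}

Let $T$ be a Galton-Watson tree whose offspring variable $D$ has mean $\mu>1$. We write
$P_T$ for the law of the process on $T$, while $P$ and $E$ also average over $T$. The
critical values defined with $P$ are those of almost every infinite $T$, see
\cite{Pem,Hua}.

Huang and Durrett \cite{HD} proved that $\lambda_1=\lambda_2=0$ if $D$ is subexponential,
that is, if $Ee^{\theta D}=\infty$ for all $\theta>0$. They also gave upper bounds for
geometric offspring. Bhamidi et al.\ \cite{BNNS} proved that $\lambda_1>0$ in all other
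cases. Nam, Nguyen and Sly \cite{NNS} showed that $\lambda_1\sim1/\mu$ as $\mu\to\infty$
if $D$ is exponentially concentrated about its mean, and raised the problem of finding the
size of $\lambda_1$ in general. To state our answer let
\begin{align*}
K&=\inf\{x>0:Ee^{D/x}\le2\},\\
\Lambda&=\sup\big\{\lambda\in(0,1):\lambda^tE[De^{t\lambda^2D}]\le1
\hbox{ for some }t\in(0,1]\big\},
\end{align*}
with $\inf\emptyset=\infty$ and $\sup\emptyset=0$.

\begin{theorem}\label{order}
For each $\mu_0>1$ there is a $C<\infty$ so that for every offspring distribution with
$\mu\ge\mu_0$,
$$
C^{-1}\Lambda\le\lambda_1\le C\Lambda,\qquad
C^{-1}\max\{\Lambda,K^{-1/2}\}\le\lambda_2\le C\max\{\Lambda,K^{-1/2}\}.
$$
\end{theorem}

\noindent
The distribution is subexponential if and only if $K=\infty$, and if and only if
$\Lambda=0$. So this is a quantitative form of the dichotomy in \cite{HD,BNNS}.
Intuitively, a vertex with $D$ children multiplies the chance of moving one step further
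by $\lambda e^{\lambda^2D}$. The exponent $t$ enters because a probability cannot exceed 1.
A similar optimization over $t$ appears in the work of Lyons and Pemantle \cite{LP} on
random walk in random environment on trees.

Whether $\lambda_1<\lambda_2$ when $D$ has an exponential moment was posed as a problem in
\cite{Hua}, and is described as unresolved in \cite{KSV}. Some examples with
$\lambda_1<\lambda_2$ are given in \cite{PS}. The next result is an exact criterion. Let
$L$ and $L'$ be the total times for which the root is infected in two independent contact
processes on the same tree, and let
$$
\lambda_*=\sup\{\lambda\ge0:E\min\{L,L'\}<\infty\}.
$$

\begin{theorem}\label{ident}
There is an absolute constant $C_0$ so that for every offspring distribution with $\mu>1$,
$$
\lambda_2=\max\{\lambda_1,\lambda_*\}\qquad\hbox{and}\qquad
(12K)^{-1/2}\le\lambda_*\le C_0K^{-1/2}.
$$
\end{theorem}

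\noindent
When $\lambda>\lambda_*$, finite traps that hold the infection for a very long time are so
common that any global survival can be turned into local survival. The proof also shows
that $\inf_tP(o\in\xi_t)>0$ for $\lambda>\lambda_2$, so our definition of $\lambda_2$
agrees with the one in \cite{HD}.

Both alternatives in Theorem \ref{ident} occur. We begin with distributions that are close
to being subexponential. Here we can find the constant in Theorem \ref{order}.

\begin{theorem}\label{equal}
Let $D_n$ be uniformly integrable offspring variables with means $\mu_n\to\mu>1$. Suppose
that $\theta_n=\sup\{\theta:E[D_ne^{\theta D_n}]\le2\mu_n\}$ is positive and tends to 0.
Then $\lambda_1=\lambda_2$ for all large $n$, and the common value satisfies
$$
\lambda_1=\lambda_2\sim\sqrt{\frac{\theta_n\log(1/\theta_n)}{2\log\mu}}.
$$
\end{theorem}

\noindent
For example, let $p_k$ be subexponential with mean $\mu\in(1,\infty)$, and let
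$P(D=k)$ be proportional to $p_ke^{-\theta k}$. For small $\theta$ the two critical values
are equal, and they are asymptotic to $\sqrt{\theta\log(1/\theta)/(2\log\mu)}$. For an
example with bounded degrees, take $D_n=n$ with probability $n^{-2}$ and $D_n=2$ otherwise.
Then $\theta_n\sim(\log n)/n$, so for large $n$
$$
\lambda_1=\lambda_2\sim\frac{\log n}{\sqrt{2n\log2}}.
$$
To our knowledge these are the first Galton-Watson trees shown to have
$0<\lambda_1=\lambda_2$. The picture is different when the mean is large compared to the
tail.

\begin{theorem}\label{large}
If $\mu\to\infty$ and $K=o(\mu^2/\log\mu)$, then $\lambda_1\sim1/\mu$ and $\lambda_2$ is of
order $K^{-1/2}$. In particular $\lambda_2/\lambda_1\to\infty$.
\end{theorem}

\noindent
For geometric($p$) offspring $K$ is of order $1/p$. Hence the bound
$\lambda_1\le p/(1-p)$ of \cite{HD} is asymptotically sharp as $p\to0$, and $\lambda_2$ is
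of order $\sqrt p$. For Poisson($d$) offspring $\lambda_2$ is of order $d^{-1/2}$ as
$d\to\infty$. The hypothesis in \cite{NNS} implies $K=O(\mu)$, and ours cannot be relaxed
to $K=O(\mu^2/\log\mu)$. To see this, let $D$ take only the values $0$ and $k\sim A\mu^2$.
Then $K\sim A\mu^2/\log\mu$, while $\Lambda\le\delta/\mu$ for large $\mu$ if
$\delta e^{A\delta^2}>1$. So Theorem \ref{order} gives $\lambda_1\le1/(2\mu)$ if $A$ is
large.

Two things are left open. We do not know if the constant in Theorem \ref{order} stays
bounded as $\mu_0\downarrow1$. Also, our constants are too crude to decide which
alternative holds for a particular distribution such as geometric($1/2$).

\subsection{Finite graphs}

Let $G_n$ be the configuration model on $n$ vertices with i.i.d.\ degrees, conditioned to
have an even sum, and suppose that for some $b>1$
$$
P(d_v\ge k)=\exp(3^{1/b}-k^{1/b})\quad\hbox{for }k\ge3.
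$$
Take $\lambda=(\log n)^{-a/2}$ and start with all vertices infected. Theorem 7 of
\cite{HD} gives survival for time $\exp(n^{1-\ep})$ when $a<b-1$. Conjecture 1 of that
paper says that the exponent $b-1$ is the right one. Our recursion confirms this.

\begin{theorem}\label{stretch}
If $a>b-1$ and $\ep>0$, then with high probability the process on $G_n$ dies out by time
$\exp(n^\ep)$.
\end{theorem}

The estimates for stars and finite trees are proved in Section 2. Theorems
\ref{order}--\ref{large} are proved in Section 3 and Theorem \ref{stretch} in Section 4.

\section{Results for stars and finite trees}

We use the graphical representation, with recovery marks at rate 1 on each vertex and
arrows at rate $\lambda$ on each directed edge. The subtree made of $v$ and its descendants
is $T_v$, and $|x|$ is the distance from $x$ to the root. The values of the positive
constants $c$ and $C$ may change from line to line.

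\subsection{An upper bound}

Let $G(o,x)=\int_0^\infty P(x\in\xi_t)\,dt$. If $o=x_0,\ldots,x_n=x$ is the path to $x$, let
$$
W(x)=\prod_{i=1}^n\Big(\lambda\prod_{y\prec x_{i-1},\ y\ne x_i}Q_y\Big).
$$

\begin{lemma}\label{tree}
On any finite rooted tree, $G(o,x)\le\sqrt{B_x}\,W(x)$ for all $x$.
\end{lemma}

\noindent
The idea of holding a vertex infected so that its subtrees become independent, and then
studying the excursions of the product, comes from \cite{BNNS,NNS}. The new points are the
anticipating notion of a quiet time and the use of duality in Step 1.

\begin{proof}
For $w\prec v$, call the arrows from $v$ to $w$ \emph{inputs} and those from $w$ to $v$
\emph{outputs}. Let $\CC_w[0,s]$ be the set of space-time points that can be reached, by
paths inside $T_w$, from the inputs in $[0,s]$. This set extends beyond time $s$. Say that
$w$ is \emph{quiet} at time $s$ if no output after time $s$ starts from a point of
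$\CC_w[0,s]$.

A path inside $T_w$ that enters $\CC_w[0,s]$ stays there. The set can be explored one input
at a time, reading only the recovery marks on it and the arrows that start from it. By the
strong Markov property for Poisson processes, at each stage of the exploration the unread
marks are still Poisson. So if we replace the marks on the explored set by fresh ones, we
get a graphical representation that is independent of what has been read, and in which
every path that avoids the explored set is still present. We call this \emph{resampling}.

Add an input at time 0 and let $\rho_w\ge0$ be the first time at which $w$ is quiet. We call
$(\rho_w,\CC_w[0,\rho_w])$ a \emph{cycle} of $w$, and put $R_w=1+\lambda E\rho_w$. Next,
without the extra inputs, let $\sigma_v$ be the first recovery mark at $v$ at which all the
children of $v$ are quiet, and let
$$
\cS_v=(\{v\}\times[0,\sigma_v])\cup\bigcup_{w\prec v}\CC_w[0,\sigma_v].
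$$
A path inside $T_v$ that starts in $\{v\}\times[0,\sigma_v)$ cannot leave $\cS_v$. Let
$M_v(x)$ be the expected length of $\{u:(x,u)\in\cS_v\}$. Then $M_v(v)=E\sigma_v$, and the
process on $T_v$ has $G(v,x)\le M_v(x)$. We will show by induction from the leaves that
\beq\label{ind}
M_v(v)\le\prod_{y\prec v}Q_y,\qquad
M_v(x)\le\lambda M_w(x)\prod_{y\prec v,\ y\ne w}Q_y\quad\hbox{for }w\prec v,\ x\in T_w.
\eeq
Squaring, summing and comparing with \eqref{rec}, this gives inductively
\beq\label{bubble}
\sum_{x\in T_v}M_v(x)^2\le B_v.
\eeq
The lemma follows by iterating \eqref{ind} along the path to $x$ and using
$M_x(x)\le\sqrt{B_x}$. At a leaf $M_v(v)=1$. Suppose now that \eqref{bubble} holds at each
$w\prec v$.

\mn
{\bf Step 1. $R_w\le Q_w$.} We have $\CC_w[0,\sigma_w]\subset\cS_w$, and $\cS_w$ does not
contain $w$ after time $\sigma_w$. Therefore
\beq\label{cycle}
\rho_w\le\sigma_w\quad\hbox{and}\quad\CC_w[0,\rho_w]\subset\cS_w.
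\eeq
In particular $R_w\le1+\lambda M_w(w)\le1+\lambda\sqrt{B_w}$.

For the other bound let $0=s_0<s_1<\cdots$ be the inputs. Let $s_i+\ell_i$ be the time of
the last output that is reached from $s_i$ but not from an earlier input, with $\ell_i=0$
if there is none. The intervals $[s_i,s_i+\ell_i]$ with $s_i\le\rho_w$ cover $[0,\rho_w)$.
Condition on $s_0,\ldots,s_i$ and on the set reached from the inputs before $s_i$. These
determine whether $s_i\le\rho_w$. By resampling, the conditional mean of $\ell_i$ is at
most the expected sum of the output times of a contact process $\xi^w$ on $T_w$ started
from $w$. By the Markov property, additivity and self-duality, this is
\begin{align*}
\lambda\int_0^\infty uP(w\in\xi^w_u)\,du
&=\lambda\int_0^\infty\!\!\int_0^\infty P(w\in\xi^w_{s+u})\,ds\,du\\
&\le\lambda\sum_xG(w,x)G(x,w)=\lambda\sum_xG(w,x)^2\le\lambda B_w.
\end{align*}
Given the other marks, $\rho_w$ is a stopping time for the inputs, so the expected number
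of $i\ge0$ with $s_i\le\rho_w$ is $R_w$. Hence $E\rho_w\le\lambda B_wR_w$, that is,
$R_w-1\le\lambda^2B_wR_w$. Since $R_w<\infty$, we conclude that $R_w\le Q_w$.

\mn
{\bf Step 2. Comparison with a renewal process.} Fix $w\prec v$. Wait for the first input,
and explore the cycle that it starts. Then resample, wait for the next input after the end
of the cycle, and repeat in the resampled system. This produces i.i.d.\ cycles, separated
by independent exponential \emph{idle} periods of rate $\lambda$.

A path from a later input either avoids the first cycle's set, and is then present in the
resampled system, or enters that set and leads to no further output. By induction on the
number of cycles, if $s$ is an idle time then $w$ is quiet at time $s$ in the original
system, and $\CC_w[0,s]$ is contained in the union of the sets of the cycles started
before time $s$.

These constructions are independent for different children, and independent of the
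recovery marks at $v$. Let $\sigma^*\ge\sigma_v$ be the first recovery mark at $v$ at which
all children are idle. The whole system regenerates at such marks. The probability that
$y$ is idle at time $s$ tends to $1/R_y$ as $s\to\infty$, so regenerations occur at
long-run rate $\prod_y1/R_y$. Thus $E\sigma^*=\prod_yR_y$.

Cycles of $w$ start at long-run rate $\lambda/R_w$, and by \eqref{cycle} each one occupies
$x\in T_w$ for an expected time of at most $M_w(x)$. The renewal-reward theorem shows that
the cycles started before $\sigma^*$ occupy $x$ for an expected total time of at most
$E\sigma^*\cdot\lambda M_w(x)/R_w$. Together with Step 1 this proves \eqref{ind}.
\end{proof}

\subsection{Lower bounds}

The first result is a version of the star estimates of \cite{CD,HD,HDp} with no polynomial
prefactor. Like them, it comes from an exponential supermartingale.

\begin{lemma}\label{star}
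Let $\eta\in(0,1)$. There are $c_\eta,\lambda_\eta>0$ so that for $\lambda\le\lambda_\eta$
and all $k$, on the star with center $o$ and $k$ leaves,
$P(L\ge e^{(1-\eta)\lambda^2k})\ge c_\eta$.
\end{lemma}

\begin{proof}
Let $a=\lambda^2k$ and $\delta=\eta/5$. For bounded $a$ it is enough that the first recovery
at $o$ comes late, so suppose $a$ is large. Run the clock only while $o$ is infected. The
number $X$ of infected leaves increases by 1 at rate $\lambda(k-X)$ and decreases by 1 at
rate $X$. At rate 1 it decreases by $N$, where $P(N=j)=\lambda(1+\lambda)^{-j-1}$ for
$j\ge0$, and it is killed if $N\ge X$. The lifetime of this chain is $L$.

Let $z=1+(1-\delta)\lambda$, so that $Ez^N=1/\delta$. Let $\phi(x)=z^{-x}$, with $\phi=1$
after killing. The generator $\mathcal A$ satisfies
$$
\mathcal A\phi(x)\le z^{-x}\big[(z-1)\big(x-\lambda(k-x)/z\big)+1/\delta\big].
$$
If $x\le(1-2\delta)\lambda k$ and $\lambda$ is small then $(k-x)/z\ge(1-\delta)k$, so the
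bracket is at most $-(1-\delta)\delta a+1/\delta\le0$. For larger $x$ we use
$\log z\ge(1-2\delta)\lambda$ to get
$$
\mathcal A\phi(x)\le(\lambda x+1/\delta)e^{-(1-2\delta)\lambda x}
\le(a+1/\delta)e^{-(1-4\delta)a}\le\tfrac14e^{-(1-\eta)a}.
$$
So, starting from $x$, the chain is killed by time $e^{(1-\eta)a}$ with probability at most
$z^{-x}+1/4$. With probability $1/e$ there is no recovery at $o$ in $[0,1]$. Then $X_1$ is
binomial with mean at least $\lambda k/3$, and $Ez^{-X_1}\le e^{-ca}\le1/4$. This gives the
lower bound $1/(2e)$.
\end{proof}

\begin{lemma}\label{push}
Let $vw$ be an edge of a tree and let $x$ be a vertex on the side of $w$. Suppose that the
process started from $w$ and confined to that side reaches $x$ within time $s$ with
probability at least $q$. Given the process on the side of $v$, if it keeps $v$ infected
for a total time of at least $\ell$, then $x$ is reached with probability at least
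$$
\tfrac16\min\{1,\ \lambda q\ell/(1+\lambda s)\}.
$$
If $x$ is at distance $r$ from $v$, the probability is at least
$\frac16\min\{1,\ell(\min\{\lambda,1\}/6)^r\}$.
\end{lemma}

\begin{proof}
Run the clock only while $v$ is infected, extending it artificially beyond $\ell$. Wait for
an arrow from $v$ to $w$, and call it a success if it leads to $x$ within $s$ units of real
time. Let the clock advance by $s$, and repeat. The trials use disjoint time intervals, so
they are independent. The clock time $\zeta$ of the first successful arrow has mean at most
$m=(1/\lambda+s)/q$, so $P(\zeta\le2m)\ge1/2$. The function $u\mapsto P(\zeta\le u)$ is
subadditive, and hence $P(\zeta\le\ell)\ge1/(2\lceil2m/\ell\rceil)\ge\frac16\min\{1,\ell/m\}$.

For the last claim we may assume $\lambda\le1$. Each vertex on the path from $w$ to $x$
passes on the infection before recovering with probability at least $\lambda/2$, and the
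mean time this takes is at most 1. So we can take $s=2(r-1)$ and
$q=\frac12(\lambda/2)^{r-1}$. Now use $1+\lambda s\le3^{r-1}$.
\end{proof}

To make arbitrarily deep traps out of bounded degrees we put stars in a row. Comparisons
of this type with oriented percolation are familiar, see \cite{MMVY}, but we need to keep
track of the exponent.

\begin{lemma}\label{chain}
There are absolute constants $A\ge2$ and $c_0,\lambda_0>0$ with the following property.
Let $\lambda\le\lambda_0$ and $a=\lambda^2k\ge A\log(1/\lambda)$. If a tree contains a path
$o=v_0,\ldots,v_m$, $m\ge1$, on which each vertex has at least $k$ children, then
$P(L>e^{c_0am})\ge c_0$.
\end{lemma}

\begin{proof}
Star $i$ consists of $v_i$ and $k-1$ of its children off the path. Call it \emph{hot} if at
least $h=\lceil\lambda k/40\rceil$ of its leaves are infected. Note that $a$ is large and
$\lambda k\ge a$.

\mn
{\bf Step 1. One star.} Suppose the center is infected for at least half of $[0,1]$. Each
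leaf is then infected at time 1 with probability at least
$e^{-1}(1-e^{-\lambda/2})\ge\lambda/8$. So any $k/2$ leaves that played no role in infecting
the center make the star hot at time 1, except with probability $e^{-ca}$.

Now suppose the star is hot at time 0, and fix $h$ infected leaves. Except with probability
$e^{-ca}$, at least $h/4$ of them have no recovery in $[0,1]$. These send arrows to the
center at total rate at least $a/160$. If the center, using only these arrows, is healthy
for half of $[0,1]$, then a Poisson variable with mean at least $a/320$ exceeds the number
of recovery marks at the center by at most 1. This has probability at most $2e^{1-a/640}$.
We conclude that for some $c_1>0$, except with probability $e^{-c_1a}$, a hot star has its
center infected for half of the next unit of time and is hot at the end of it.

\mn
{\bf Step 2. Two stars.} Let $\tau$ be an even integer in $[e^{c_1a/2},2e^{c_1a/2}]$. Suppose
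star $i$ is hot at time 0, and let $|j-i|=1$. Except with probability $\tau e^{-c_1a}$, the
event in Step 1 occurs for star $i$ in each of the first $\tau$ unit intervals. Given this,
the following happens with probability at least $c\lambda$, independently in each interval
$[2u,2u+2]$: $v_j$ is infected by $v_i$ in the first half, $v_j$ has no recovery mark, and
star $j$ is made hot during the second half. After the first success, Step 1 keeps star $j$
hot at integer times. If $A\ge4/c_1$ then $\lambda\tau\ge e^{c_1a/4}$. So star $j$ fails to be
hot at time $\tau$ with probability at most
$$
2\tau e^{-c_1a}+e^{-c\lambda\tau/2}\le\delta:=e^{-c_1a/3}.
$$
Only the marks on the two stars and on the edge between them have been used.

\mn
{\bf Step 3. Percolation.} Suppose star 0 is hot at time 0. Consider the sites $(i,n)$ with
$0\le i\le m$, $n\ge0$ and $i+n$ even. Call the edge from $(i,n)$ to $(i\pm1,n+1)$
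\emph{closed} if star $i$ is hot at time $n\tau$ and the transfer in Step 2 fails. Given the
past, the edges in one row that correspond to disjoint pairs of stars are independent. By
passing to one of the two classes of alternate path edges, we see that any $N$ edges are
all closed with probability at most $\delta^{N/2}$.

Let $J\le J_m:=\delta^{-m/5}$ be even. If star 0 is not hot at time $J\tau$, there is no open
path from $(0,0)$ to $(0,J)$. The usual contour argument \cite{Dur} in the box
$[0,m]\times[0,J]$ then gives a self-avoiding dual path from the left side to one of the
other three sides, such that each of its steps to the right crosses a closed edge. At least
half of its steps are to the right. There are at most $2N3^N$ such paths of length $N$ that
end on the top or bottom. There are at most $J3^N$ that end on the right, and these have
$N\ge m$. Since $\delta$ is small, the probability of a contour is at most
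$$
\sum_{N\ge1}2N(3\delta^{1/4})^N+J_m\sum_{N\ge m}(3\delta^{1/4})^N\le1/4.
$$
By Step 1, with probability at least $2/3$ the root is infected for half of
$[J\tau,J\tau+1]$. With probability at least $1/2$ this happens for a third of the even
$J\le J_m$, and then $L\ge J_m/12$. Finally, starting from $o$ alone, star 0 is hot at time
1 with probability at least $1/(2e)$.
\end{proof}

\section{Proofs of results for Galton-Watson trees}

When $K=\infty$ we have $\Lambda=0$, and $\lambda_2=0$ by Theorem 3 of \cite{HD}. The easy
inequality $\lambda_*\le\lambda_2$, proved below, then settles this case. From now on
$K<\infty$. Since $x\le Ke^{x/2K}$ we have $E[De^{D/2K}]\le2K$, so H\"older's inequality
gives
\beq\label{holder}
E[De^{\theta D}]\le\mu(2K)^{2K\theta}\quad\hbox{for }0\le\theta\le1/(2K).
\eeq
An infinite tree contains a half-line, on which the process survives locally when
$\lambda>2$, see \cite{HL,DG}. Hence $\lambda_2\le2$.

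\subsection{Extinction}

Let $T^n$ consist of the first $n$ generations of $T$, and let $B^{(n)}$ and $Q^{(n)}$ be
the values of \eqref{rec} at its root.

\begin{lemma}\label{die}
(i) Let $t\in(0,1]$. If $E[(Q^{(n)})^t]\le e^\theta$ for all $n$, where $\theta\ge0$, and
$\lambda^tE[De^{\theta D}]<1$, then the process dies out.

\noindent
(ii) If $12\lambda^2K\le1$, then $EL\le\sqrt2$ and $EQ^{(n)}\le e^{5\lambda^2}$ for all $n$.
\end{lemma}

\begin{proof}
(i) To survive, the process on $T^n$ must reach generation $n$. An infection lasts for a
mean time of 1, so by Lemma \ref{tree} a vertex with $|x|=n$ is reached with probability
at most $\min\{1,W(x)\}\le W(x)^t$. The factors $Q_y$ in $W(x)$ come from disjoint subtrees
off the path to $x$. Therefore
$E\sum_{|x|=n}W(x)^t\le(\lambda^tE[De^{\theta D}])^n\to0$.

(ii) If $EB^{(n)}\le2$ then \eqref{simple} gives $EB^{(n+1)}\le Ee^{12\lambda^2D}\le2$. So
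$EB^{(n)}\le2$ for all $n$. Lemma \ref{tree} and monotone convergence give $EL\le\sqrt2$,
and the last claim follows from $Q^{(n)}\le1+\frac52\lambda^2B^{(n)}$.
\end{proof}

Below $\lambda_1$ the variables $B^{(n)}$ need not have bounded means, so we turn to
fractional moments.

\begin{lemma}\label{frac}
Let $\eta,t\in(0,1]$, $\theta=(1+6\eta)t\lambda^2$, $k_0=\eta/(24\lambda^2)$, and
$$
\kappa=(6\lambda^2/\eta)^{t/2}E[De^{\theta D}],\qquad
\kappa'=(6\lambda^2/\eta)^{t/2}E[De^{\theta D};D>k_0].
$$
If $\kappa+5\kappa'/\eta+120\lambda/\eta^2\le1$, then the process dies out.
\end{lemma}

\begin{proof}
Put $s=t/2$, $\ep=6\lambda^2$ and $\beta=(1+2\eta)\lambda^2\le3\lambda^2$. Call $w$
\emph{light} if $B_w\le1+\eta$ and \emph{heavy} otherwise. Let $Y_w=1$ if $w$ is light and
$Y_w=1+\ep B_w$ if it is heavy. Since $\lambda\le\eta^2/120$, a light vertex has
$\lambda^2B_w\le\beta$ and $Q_w\le e^\beta$. From \eqref{rec} and \eqref{simple} we get
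$Q_w\le e^\beta Y_w^{1/2}$ for all $w$. If the root has $D$ children we also get
$$
B_o\le\Gamma\Pi,\quad\hbox{where}\quad
\Gamma=(1+\beta D)e^{2\beta D}\quad\hbox{and}\quad\Pi=\prod_{w\prec o}Y_w.
$$
We claim that
\beq\label{point}
Y_o^s-1\le\Big[(\ep\Gamma)^s+\frac{8\ep}\eta\Big](\Pi^s-1)
+\big[s\ep+3s\beta D(\ep\Gamma)^s\big]1_{\{D>k_0\}}.
\eeq
We may assume $o$ is heavy. Differentiating in $z$ shows that
$(1+uz)^s\le(1+u)^s+u^s(z^s-1)$ for $u\ge0$ and $z\ge1$. Hence
$$
Y_o^s-1\le\big[(1+\ep\Gamma)^s-1\big]+(\ep\Gamma)^s(\Pi^s-1).
$$
If $D\le k_0$ then $\Gamma\le e^{3\eta/8}\le1+\eta/2$. As $o$ is heavy, $\Pi\ge1+\eta/3$, and
so $\Pi^s-1\ge s\eta/4$. The term in square brackets is then at most
$2s\ep\le(8\ep/\eta)(\Pi^s-1)$. If $D>k_0$, the same inequality with $u=\ep$ and $z=\Gamma$
bounds it by $s\ep+\ep^s(\Gamma^s-1)\le s\ep+(\ep\Gamma)^ss\log\Gamma$. Since
$\log\Gamma\le3\beta D$, this proves \eqref{point}.

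Let $m_n=EY_o^s-1$ on $T^n$. We show by induction that $m_n\le m:=\eta t\lambda^2$. Clearly
$m_0=0$. If $m_{n-1}\le m$, then on $T^n$ we have $E[\Pi^s-1\mid D]\le mDe^{mD}$. The bound
$1+x\le\eta^{-1}e^{\eta x}$ gives $(\ep\Gamma)^se^{mD}\le(\ep/\eta)^se^{\theta D}$. Also
$\mu\le E[De^{\theta D}]\le1/\lambda$ because $\kappa\le1$, so $P(D>k_0)\le24\lambda/\eta$.
Taking expectations in \eqref{point},
$$
m_n\le m\Big(\kappa+\frac{48\lambda}\eta\Big)+3t\lambda^2\cdot\frac{24\lambda}\eta
+\frac92t\lambda^2\kappa'\le m.
$$
It follows that $E[(Q^{(n)})^t]\le e^{t\beta}(1+m)\le e^\theta$. Since
$\lambda^tE[De^{\theta D}]\le\kappa<1$, Lemma \ref{die}(i) applies.
\end{proof}

\subsection{Survival}

A \emph{cut} is a random finite set $X$ of vertices other than $o$, none descended from
another, with the following property. Let $T^\circ$ be what is left after deleting the
subtrees $T_x$, $x\in X$. Then, given $(T^\circ,X)$, these subtrees are independent copies
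of $T$. For $x\in X$, let $h_x$ be the probability, given $(T^\circ,X)$, that the process on
$T^\circ$ sends an arrow to $x$.

Part (ii) of the next lemma adapts the return arguments of Pemantle \cite[Lemma 2.4]{Pem}
and Lalley and Sellke \cite{LS}. Part (iii) is close to the branching process comparison of
Huang \cite{Hua}.

\begin{lemma}\label{cut}
(i) If $E\sum_{x\in X}h_x>1$ for some cut, then the process survives with positive
probability.

\noindent
(ii) If $E\sum_{x\in X}h_x^2>1$ for some cut, then $\inf_tP(o\in\xi_t)>0$. In particular
$\lambda\ge\lambda_2$.

\noindent
(iii) If the process survives with positive probability, then $E\sum_{|x|=n}h_x>1$ for some
$n\ge1$, where the cut is generation $n$.
\end{lemma}

\begin{proof}
(i) When $x\in X$ first receives an arrow, start a copy of the construction in $T_x$. This
gives a supercritical branching process of infected vertices. The expected number of
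vertices reached by time $t$ is at most $\sum_n(\mu\lambda t)^n/n!<\infty$, so if infinitely
many are reached the process survives.

(ii) Let $f(t)=P(o\in\xi_t)$. Let $h_x(s)$ be the probability that the arrow is sent by time
$s$, and choose $s$ so that $E\sum h_x(s)^2>1$. Fix $t>2s$. Let $\tau_x$ be the time of the
first arrow into $x$ from the process on $T^\circ$. Let $t-\hat\tau_x$ be the last time at
which an arrow from $x$ to its parent is followed by a path in $T^\circ$ to $(o,t)$. Let $N$
be the number of $x\in X$ with $\tau_x\le s$ and $\hat\tau_x\le s$. By time reversal and the
independence of disjoint time intervals, the law of $N$ does not depend on $t$, and
$EN=E\sum h_x(s)^2>1$. So we can fix $\chi\in(0,e^{-2s-1})$ with
$$
\chi':=E[1-(1-\chi)^N]>\chi.
$$
Condition on everything outside the subtrees $T_x$. For the $N$ chosen vertices, the events
that there is a path in $T_x$ from $(x,\tau_x)$ to $(x,t-\hat\tau_x)$ are independent and
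have probabilities $f(t-\tau_x-\hat\tau_x)$. Each of them implies $o\in\xi_t$. Hence, if
$f\ge\chi$ on $[0,t)$, then $f(t)\ge\chi'$. Now $f(t+u)\ge e^{-u}f(t)$ for all $t,u\ge0$. This
shows that $f\ge\chi$ on $[0,2s+1]$, and that any bounded interval $[0,t)$, $t>2s$, on which
$f\ge\chi$ can be extended. So $f\ge\chi$ everywhere.

(iii) Let $\Sigma_n$ be the sum over $|x|=n$ of the time for which $x$ is infected in the
process on $T^n$. Given $T^n$ and its marks, Jensen's inequality shows that with probability
at least $e^{-\lambda\mu\Sigma_n}$ this process sends no arrow to generation $n+1$, in which
case the infection dies out. By L\'evy's 0-1 law, $\Sigma_n\to\infty$ almost surely on the
event of survival. Lemma \ref{push} gives, for some $c_r>0$,
$$
E\sum_{|x|=n+r}h_x\ge\frac{\mu^r}6E\min\{1,c_r\Sigma_n\}.
$$
Choose $r$ so that $\mu^rP(\hbox{survival})>6$ and let $n\to\infty$.
\end{proof}

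\begin{lemma}\label{spread}
Let $\eta\in(0,1)$. There are $c,\lambda'_\eta>0$, depending only on $\eta$, so that for
$\lambda\le\lambda'_\eta$ and any integers $r(k)\ge1$ there is a cut with
$$
E\sum_{x\in X}h_x^j\ge cE\Big[D\mu^{r(D)-1}
\min\big\{1,e^{(1-\eta)\lambda^2D}(\lambda/6)^{r(D)}\big\}^j\Big]\quad\hbox{for }j=1,2.
$$
\end{lemma}

\begin{proof}
If the root has $k$ children, let $X$ be the part of generation $r(k)$ that lies in the
subtrees of the first $\lceil\eta k/2\rceil$ of them. Apply Lemma \ref{star}, with $\eta/2$,
to the star formed by the other children, and then apply Lemma \ref{push}.
\end{proof}

\subsection{Proof of Theorem \ref{ident}}

Let $F(\ell)=E[P_T(L>\ell)^2]$, so that $E\min\{L,L'\}=\int_0^\infty F(\ell)\,d\ell$. On the
event of local survival $L=\infty$ almost surely, so $\lambda_*\le\lambda_2$. Thus
$\lambda_2\ge\max\{\lambda_1,\lambda_*\}$. Lemma \ref{die}(ii) gives
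$\lambda_*\ge(12K)^{-1/2}$.

\mn
{\bf Step 1. $\lambda_2\le\max\{\lambda_1,\lambda_*\}$.} Fix $\lambda$ larger than both.
Constants in this step may depend on $\lambda$ and $D$. For $|x|=n$ let $p_x$ be the
probability that the process on $T^{n-1}$ sends an arrow to $x$ by time $s$. By Lemma
\ref{cut}(iii) we can choose $n$ and $s$ so that
$$
u:=E\sum_{|x|=n}p_x>1.
$$
For $|x|=jn$, divide the path to $x$ into $j$ blocks of length $n$. Let $\pi_x$ be the
product of the $j$ corresponding probabilities, each computed in the subtree of the first
vertex of its block. Then $x$ is reached by time $js$ with probability at least $\pi_x$.
Let $S_j$ be a random walk whose steps have law $u^{-1}E\sum_{|x|=n}p_x\delta_{-\log p_x}$.
The mean step $m$ is in $(0,\infty)$, because $0<p_x<1$ and $p\log(1/p)\le1$. The branching
property gives $E\sum_{|x|=jn}\pi_xg(-\log\pi_x)=u^jEg(S_j)$ for $g\ge0$. In particular, for
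$z>0$,
\beq\label{many}
E\sum_{|x|=jn}\min\{1,z\pi_x\}^2=u^jz\,Ee^{-|S_j-\log z|}.
\eeq

Next we put a trap beside the root. If $o$ has at least two children, call the first two
$y$ and $w$, and let $X$ consist of the vertices $jn$ generations below $w$. Otherwise let
$X=\emptyset$. This is a cut, and the whole of $T_y$ belongs to $T^\circ$. With probability
$\lambda/(1+\lambda)$ the root infects $y$ before it recovers. After that, with probability
$P_{T_y}(L>\ell)$, the process inside $T_y$ keeps $y$ infected for a total time of more than
$\ell$. Starting from $o$, and without using $T_y$, a given $x\in X$ is reached within time
$1+js$ with probability at least $c\pi_x$, where $\pi_x$ is computed in $T_w$. Lemma
\ref{push}, applied to the edge $yo$, gives
$$
h_x\ge c\,P_{T_y}(L>\ell)\min\{1,\ell\pi_x/j\}.
$$
Take $j=\lceil(\log\ell)/m\rceil$ and $z=\ell/j$. As $\ell\to\infty$,
$(S_j-\log z)/j\to0$ in probability. The trees $T_y$ and $T_w$ are independent and
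$P(D\ge2)>0$, so \eqref{many} yields
$$
E\sum_{x\in X}h_x^2\ge F(\ell)\,\ell^{1+\ep-o(1)},\qquad\hbox{where }\ep=(\log u)/m>0.
$$
Since $\int F=\infty$, there are arbitrarily large $\ell$ with $F(\ell)\ge\ell^{-1-\ep/2}$.
For one of them the right-hand side exceeds 1, and Lemma \ref{cut}(ii) applies.

\mn
{\bf Step 2. $\lambda_*\le C_0K^{-1/2}$.} There is an integer $k\ge K/4$ with
$P(D\ge k)\ge e^{-10k/K}$. Indeed, if not then
$$
Ee^{2D/K}\le e^{1/2}+\int_{K/4}^\infty\frac2Ke^{-8x/K}\,dx<2,
$$
contrary to the definition of $K$. Let $\lambda=C_1K^{-1/2}$, where $C_1$ is a large absolute
constant, and let $a=\lambda^2k$. Then $a\ge C_1^2/4$ and $P(D\ge k)\ge e^{-10a/C_1^2}$. We may
assume $\lambda\le\min\{\lambda_0,\lambda'_{1/2}\}$, since otherwise the result follows from
$\lambda_*\le\lambda_2\le2$.

If $a\le A\log(1/\lambda)$ then $\lambda^{-2}\ge e^{2a/A}$. Lemma \ref{spread} with
$\eta=1/2$ and $r\equiv1$ gives
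$$
E\sum_{x\in X}h_x^2\ge c\,a\,e^{-10a/C_1^2}\min\{\lambda^{-2},e^a/36\}>1
$$
if $C_1$ is large. Hence $\lambda\ge\lambda_2\ge\lambda_*$.

If $a>A\log(1/\lambda)$, follow the line of first children from the root. With probability
$P(D\ge k)^{m+1}$ it starts with a path as in Lemma \ref{chain}, so
$F(e^{c_0am})\ge c_0^2e^{-10a(m+1)/C_1^2}$ for all $m$. If $10/C_1^2<c_0$ then $\ell F(\ell)$ is
unbounded. As $F$ is nonincreasing, $\int F=\infty$, and again $\lambda\ge\lambda_*$. \qed

\subsection{The size of the critical values}

\noindent
{\bf Proof of Theorem \ref{order}.} By Theorem \ref{ident} it is enough to treat $\lambda_1$.

For the lower bound take $\nu\in(0,1)$ and $t'\in(0,1]$ with
$\nu^{t'}E[De^{t'\nu^2D}]\le1$. Note that $\nu^{t'}\le1/\mu_0$. Choose $M>1$ with
$\mu_0^{M-1}\ge7$, and then $c\le1/840$ with $7Mc^2\le1$. Apply Lemma \ref{frac} with
$\lambda=c\nu$, $\eta=1$ and $t=\min\{1,Mt'\}$. We have $\theta=7t\lambda^2\le t'\nu^2$, so
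$$
\kappa'\le\kappa\le(\sqrt6\,c)^t\nu^{t-t'}.
$$
The right-hand side is at most $\sqrt6\,c$ if $t=1$, and at most $\mu_0^{1-M}$ if $t=Mt'$.
In both cases $\kappa\le1/7$, and the process dies out. Hence $\lambda_1\ge c\Lambda$.

For the upper bound let $\nu=2\Lambda$ and $\lambda=6C\nu$, with $C\ge1$ large. Since
$\lambda_1\le2$ we may assume $\lambda\le\min\{\lambda'_{1/2},1\}$. By the definition of
$\Lambda$,
\beq\label{above}
\nu^tE[De^{t\nu^2D}]>1\quad\hbox{for all }t\in(0,1].
\eeq
Let $\ell=\log(1/(C\nu))$ and $z=z(k)=18C^2\nu^2k/\ell$. Use Lemma \ref{spread} with $\eta=1/2$
and $r(k)=\max\{1,\lfloor z\rfloor\}$. It gives $E\sum h_x\ge cE[Dg(D)]$, where
$$
g(k)=e^{(z-1)\ell}\ \hbox{ if }z<1,\qquad g(k)=\mu^{\lfloor z\rfloor-1}\ \hbox{ if }z\ge1.
$$
If $\mu^2\nu\ge1$ then $\mu\ge e^{\ell/2}$, so $g(k)\ge e^{(z/2-1)\ell}\ge C\nu e^{\nu^2k}$ for
all $k$. Taking $t=1$ in \eqref{above} gives $E[Dg(D)]\ge C$.

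If $\mu^2\nu<1$, take $t=2\log\mu/\log(1/\nu)$ and put $U=\nu^2D/\log(1/\nu)$. Then
\eqref{above} says that $E[D\mu^{2U}]>\mu^2$, and so
$$
E[D\mu^{2U};U>1/4]\ge\mu^2-\mu^{3/2}\ge\mu_0^2-\mu_0^{3/2}.
$$
When $U>1/4$ we have $z(D)\ge18C^2U$, so $\lfloor z(D)\rfloor-1\ge2U+C^2$. Therefore
$E[Dg(D)]\ge\mu_0^{C^2}(\mu_0^2-\mu_0^{3/2})$. In both cases Lemma \ref{cut}(i) gives survival
once $C$ is large enough in terms of $\mu_0$. \qed

\mn
{\bf Proof of Theorem \ref{equal}.} Suppose $\vartheta_n\to0$ and
$E[D_ne^{\vartheta_nD_n}]$ is bounded. For $0<\gamma<1$, H\"older's inequality gives
$$
E[D_ne^{\gamma\vartheta_nD_n};D_n>k]\le
\big(E[D_ne^{\vartheta_nD_n}]\big)^\gamma\big(E[D_n;D_n>k]\big)^{1-\gamma}.
$$
By uniform integrability the left-hand side tends to 0 as $k\to\infty$, uniformly in $n$.
Hence $E[D_ne^{\gamma\vartheta_nD_n}]\to\mu$. This has two consequences.

\mn
(a) If $\gamma<1$ then $E[D_ne^{\gamma\theta_nD_n}]\to\mu$, and the part that comes from
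$D_n>k_n$ tends to 0 whenever $k_n\to\infty$.

\noindent
(b) If $\gamma>1$ then $E[D_ne^{\gamma\theta_nD_n}]\to\infty$. For otherwise, along a
subsequence, the expectation would tend to $\mu$ at every $\gamma'\in(1,\gamma)$, contrary to
the definition of $\theta_n$.

\medskip
Let $\lambda^2=\gamma\theta_n\log(1/\theta_n)/(2\log\mu)$, so that
$\lambda^2\log\mu/\log(1/\lambda)\sim\gamma\theta_n$. If $\gamma<1$, choose $\eta$ with
$\gamma(1+\eta)(1+6\eta)<1$, and use Lemma \ref{frac} with
$t=(1+\eta)\log\mu/\log(1/\lambda)$. By (a), $\kappa\to\mu^{-\eta}<1$ and $\kappa'\to0$. So the
process dies out for large $n$.

If $\gamma>1$, choose $\eta$ with $\gamma(1-\eta)>1$. Let
$z(k)=(1-\eta)\lambda^2k/\log(6/\lambda)$, and use Lemma \ref{spread} with
$r(k)=\max\{1,\lfloor z(k)\rfloor\}$. The minimum there equals 1 when $z(k)\ge1$, so
$$
E\sum_{x\in X}h_x^2\ge c\mu_n^{-2}\big(E[D_n\mu_n^{z(D_n)}]-\mu_n^2\big).
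$$
Here $\mu_n^{z(k)}=e^{\vartheta_nk}$ with $\vartheta_n\sim\gamma(1-\eta)\theta_n$. By (b) the
right-hand side tends to infinity, so $\lambda\ge\lambda_2$ for large $n$. This proves the
asymptotics for both critical values.

For the equality it is enough, by Theorem \ref{ident}, to show that
$\lambda_1^2K_n\to\infty$, that is, $K_n\theta_n\log(1/\theta_n)\to\infty$. If this were bounded
along a subsequence, then eventually $K_n\le1/(4\theta_n)$, and \eqref{holder} would give
$$
E[D_ne^{2\theta_nD_n}]\le\mu_n\exp\big(4K_n\theta_n\log(1/\theta_n)\big)=O(1).
$$
This contradicts (b). \qed

\mn
{\bf Proof of Theorem \ref{large}.} Lemma \ref{cut}(i), applied to generation 1, gives
$\lambda_1\le1/(\mu-1)$. Let $\lambda=\gamma/\mu$ with $\gamma<1$. Then
$\lambda^2K\log(2K)\to0$, so \eqref{holder} gives $\lambda E[De^{5\lambda^2D}]\to\gamma$. Both
parts of Lemma \ref{die} apply, with $t=1$, and the process dies out. Thus
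$\lambda_1\sim1/\mu$. Since $1/\mu=o(K^{-1/2})$, Theorem \ref{ident} does the rest. \qed

\section{Proof of the result for finite graphs}

We will delete a small set of vertices so that the rest of $G_n$ looks locally like a
tree, show that the process dies quickly there, and then pay to keep the deleted vertices
healthy. Let
$$
\gamma=\min\{\ep,1\}/(7b),\qquad r=\lfloor\gamma\log n/\log\log n\rfloor,\qquad
\Delta=(2\log n)^b.
$$
Condition on the degrees, and let $D+1$ have their size-biased empirical distribution.
With high probability all degrees are at most $\Delta$ and $E\exp(D^{1/b}/2)\le C$. Since
$a>b-1$, we have $\lambda^2\Delta=o(\log n)$, and $\lambda^2k=o(k^{1/b})$ uniformly for
$k\le\Delta$.

\mn
{\bf Moments on the tree.} Fix a large $s$. By the last paragraph
$Ee^{12s\lambda^2D}\to1$ and $\|De^{5\lambda^2D}\|_s\le C_s$. For large $n$, induction using
\eqref{simple} shows that $\|B\|_s\le2$ and $\|Q\|_s\le e^{5\lambda^2}$ at the root of any
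truncation of the Galton-Watson tree with offspring $D$. Let
$$
H_j=\sum_{|x|=j}\sqrt{B_x}\,W(x).
$$
Conditioning on the first generation and using Minkowski's inequality gives
$\|H_j\|_s\le2(C_s\lambda)^j$. If instead the root has a fixed number $d\le\Delta$ of
children, the same argument gives $\|H_j\|_s\le n^{o(1)}(C_s\lambda)^j$. Now
$(C_s\lambda)^r=n^{-a\gamma/2+o(1)}$. So if $s$ is large enough, Markov's inequality shows
that the tree truncated at depth $r$ satisfies
\beq\label{good}
\sum_{j\le r}H_j\le n^\gamma\quad\hbox{and}\quad\lambda\Delta H_r\le1/2,
\eeq
except with probability $n^{-2}$.

\mn
{\bf Neighborhoods in the graph.} Explore $G_n$ from $v$ by pairing all the half-edges
within distance $r$. This takes at most $N=n^{b\gamma+o(1)}$ pairings. Call $v$ \emph{clean}
if each of them leads to a new vertex. This fails with probability $O(N^2\Delta/n)$, so with
high probability the set $Z$ of vertices that are not clean has $|Z|\le n^{3b\gamma}$.

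The probability that $v$ is clean and its ball of radius $r$ is a given tree is at most
$(1-2N/n)^{-N}\le2$ times the corresponding Galton-Watson probability. So with high
probability \eqref{good} holds for the ball around every clean vertex.

\mn
{\bf Extinction.} Let $\chi(I)=E\int_0^\infty|\xi^I_t|\,dt$ for the process on $G_n-Z$ started
from the set $I$, and let $\bar\chi=\max_v\chi(\{v\})<\infty$. A path from $v$ either stays
in the ball of radius $r$ around $v$, or leaves it for the first time through some arrow.
By Lemma \ref{tree} the expected number of such arrows is at most $\lambda\Delta H_r$. Thus
\eqref{good} gives $\bar\chi\le n^\gamma+\bar\chi/2$, that is, $\bar\chi\le2n^\gamma$. Since
$\chi(I)\le\bar\chi|I|$,
$$
\frac d{dt}E\chi(\xi_t)=-E|\xi_t|\le-E\chi(\xi_t)/\bar\chi.
$$
Also $\chi(I)\ge1$ when $I\ne\emptyset$. So from any initial state, the process on $G_n-Z$ is
still alive at time $t=n^{2\gamma}$ with probability at most $n\bar\chi e^{-t/\bar\chi}\le1/2$.

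Independently of this, with probability at least $2^{-|Z|}e^{-2\Delta|Z|t}$, every vertex of
$Z$ has a recovery mark in $[0,t]$ and no edge touching $Z$ carries an arrow. Each time
interval of length $t$ therefore kills the process on $G_n$ with probability at least
$\exp(-n^{6b\gamma})$. It follows that with high probability the process is dead by time
$\exp(n^{7b\gamma})\le\exp(n^\ep)$. This proves Theorem \ref{stretch}. \qed

\begin{thebibliography}{99}

\bibitem{BNNS} S. Bhamidi, D. Nam, O. Nguyen and A. Sly (2021). Survival and extinction of
epidemics on random graphs with general degree. {\it Ann. Probab.} 49, 244--286.

\bibitem{CD} S. Chatterjee and R. Durrett (2009). Contact processes on random graphs with
power law degree distributions have critical value 0. {\it Ann. Probab.} 37, 2332--2356.

\bibitem{Dur} R. Durrett (1984). Oriented percolation in two dimensions.
{\it Ann. Probab.} 12, 999--1040.

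\bibitem{DG} R. Durrett and D. Griffeath (1983). Supercritical contact processes on $\ZZ$.
{\it Ann. Probab.} 11, 1--15.

\bibitem{Fer} J. Fernley (2026). The local survival threshold of the contact process on
regular and periodic trees. arXiv:2611.37823.

\bibitem{Har} T. E. Harris (1974). Contact interactions on a lattice.
{\it Ann. Probab.} 2, 969--988.

\bibitem{HL} R. Holley and T. M. Liggett (1978). The survival of contact processes.
{\it Ann. Probab.} 6, 198--206.

\bibitem{Hua} X. Huang (2020). Exponential growth and continuous phase transitions for the
contact process on trees. {\it Electron. J. Probab.} 25, paper 77.

\bibitem{HD} X. Huang and R. Durrett (2020). The contact process on random graphs and
Galton-Watson trees. {\it ALEA} 17. Numbering as in arXiv:1810.06040.

\bibitem{HDp} X. Huang and R. Durrett (2019). The contact process on periodic trees.
arXiv:1909.10441.

\bibitem{Jo} Y. Jo (2024). The Eyring-Kramers law for the extinction time of the contact
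process on stars. arXiv:2405.09501.

\bibitem{KSV} J. Komj\'athy, M. Seiler and D. Valesin (2026). How communities help
epidemics persist. arXiv:2611.27843.

\bibitem{LS} S. P. Lalley and T. Sellke (1998). Limit set of a weakly supercritical contact
process on a homogeneous tree. {\it Ann. Probab.} 26, 644--657.

\bibitem{Lig} T. M. Liggett (1996). Multiple transition points for the contact process on
the binary tree. {\it Ann. Probab.} 24, 1675--1710.

\bibitem{LP} R. Lyons and R. Pemantle (1992). Random walk in a random environment and
first-passage percolation on trees. {\it Ann. Probab.} 20, 125--136.

\bibitem{MMVY} T. Mountford, J.-C. Mourrat, D. Valesin and Q. Yao (2016). Exponential
extinction time of the contact process on finite graphs.
{\it Stochastic Process. Appl.} 126, 1974--2013.

\bibitem{NNS} D. Nam, O. Nguyen and A. Sly (2022). Critical value asymptotics for the
contact process on random graphs. {\it Trans. Amer. Math. Soc.} 375. arXiv:1910.13958.

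\bibitem{Pem} R. Pemantle (1992). The contact process on trees.
{\it Ann. Probab.} 20, 2089--2116.

\bibitem{PS} R. Pemantle and A. M. Stacey (2001). The branching random walk and contact
process on Galton-Watson and nonhomogeneous trees. {\it Ann. Probab.} 29, 1563--1590.

\bibitem{Sta} A. M. Stacey (1996). The existence of an intermediate phase for the contact
process on trees. {\it Ann. Probab.} 24, 1711--1726.

\end{thebibliography}

\end{document}
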